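# A p-adic analogue of Pfister's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kochen solved the $p$-adic version of Hilbert's 17th problem: a rational function over $\mathbb Q_p$ takes only integral values if and only if it has a certain expression in values of the Kochen operator. We prove that a single expression, depending only on $p$ and the number of variables, represents all such functions, whatever their degree. More generally, the $p$-Pythagoras number of Anscombe, Dittmann and Fehm is uniformly bounded on fields of transcendence degree at most $n$ over a $p$-adic field. As a consequence, one form with integer coefficients detects whether a smooth $\mathbb Q_p$-variety of dimension at most $n$ has a rational point.

## 1. Introduction

### The problem and previous results

Artin proved that a nonnegative function in $\mathbb R(X_1,\dots,X_n)$ is a sum of squares. Pfister [Pf] proved that $2^n$ squares suffice, independently of the degree.

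A *$p$-valuation* on a field of characteristic $0$ is a valuation $v$ with residue field $\mathbb F_p$ for which $v(p)$ is the least positive value. A field is *formally $p$-adic* if it has one. Let $R_p(F)$ be the intersection of the rings of all $p$-valuations of $F$, with $R_p(F)=F$ if there are none. The role of squaring is played by the Kochen operator
$$\gamma(X)=\frac1p\cdot\frac{X^p-X}{(X^p-X)^2-1}.$$
The analogue of Artin's theorem, due to Kochen [Ko] and Roquette (see [PR, §6] and [ADF, §2.1]), is
$$R_p(F)=\Big\{\frac{a}{1+pb}\;:\;a,b\in\mathbb Z[\gamma(F)],\ 1+pb\ne0\Big\}.\tag{1}$$
For $F=\mathbb Q_p(X_1,\dots,X_n)$, this ring consists of the rational functions whose values on $\mathbb Q_p^n$, where defined, lie in $\mathbb Z_p$.

Anscombe, Dittmann and Fehm [ADF] introduced the *$p$-Pythagoras number* $\pi_p(F)\in\mathbb N\cup\{\infty\}$, which measures how complicated the expressions in (1) need to be. The best previous bounds are as follows.

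* $\pi_p(\mathbb Q_p)=1$, and $\pi_p(F)\le3$ for pseudo $p$-adically closed fields $F$ (Grob; see [ADF, §2.2]).
* $\pi_p$ is uniformly bounded on number fields. This analogue of Siegel's theorem is the main result of [ADF].
* The growth of the invariant in finite extensions is bounded [ADF].

In a related direction, Becher, Daans and Dittmann [BDD] treat function fields in one variable over fields such as $\mathbb Q_p$. They give uniform existential definitions of the individual valuation rings containing the constants.

None of these results bounds $\pi_p$ for a formally $p$-adic function field of positive dimension. To my knowledge the analogue of Pfister's theorem has been open even for $\mathbb Q_p(X)$. We prove it in every dimension.

### Results

**Theorem A.** *For every prime $p$ and every $n\ge0$ there are $M\in\mathbb N$ and $g,h\in\mathbb Z[Y_1,\dots,Y_M]$ with the following property. Let $k$ be a field with a henselian $p$-valuation, for example $\mathbb Q_p$ or any $p$-adically closed field. If $F/k$ has transcendence degree at most $n$, then $R_p(F)$ is exactly the set of defined values of*
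$$\frac{g(\gamma(x_1),\dots,\gamma(x_M))}{1+p\,h(\gamma(x_1),\dots,\gamma(x_M))},\qquad x_1,\dots,x_M\in F.$$

Pfister also proved that a function field of dimension $n$ over $\mathbb R$ is nonreal if and only if the sum of $2^n+1$ squares is isotropic over it. This statement has an analogue too.

**Theorem B.** *For every $p$ and $n$ there is a homogeneous form $\Psi$ with integer coefficients such that a field $F$ as in Theorem A fails to be formally $p$-adic if and only if $\Psi$ has a nontrivial zero in $F$. In particular, a smooth irreducible $\mathbb Q_p$-variety $X$ of dimension at most $n$ has $X(\mathbb Q_p)=\emptyset$ if and only if $\Psi$ is isotropic over $\mathbb Q_p(X)$.*

We work in the general setting of [ADF]. Fix a number field $K$ and a prime $\mathfrak p$ above $p$, with valuation ring $\mathcal O_{\mathfrak p}\subset K$ and uniformizer $\varpi$. Fix a pair $\tau=(e,f)$ of positive integers, and put $q=|\mathcal O_{\mathfrak p}/\varpi|^f$.

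For a field $F\supseteq K$, let $\mathcal V(F)$ be the set of valuations $v$ of $F$ with $\mathcal O_{\mathfrak p}\subseteq\mathcal O_v$ and $v(\varpi)>0$. Call $v\in\mathcal V(F)$ *admissible* if

* **(A1)** $x^q-x\in\mathfrak m_v$ for all $x\in\mathcal O_v$, and
* **(A2)** $e\,v(x)\ge v(\varpi)$ for all $x\in\mathfrak m_v$.

Condition (A1) says that the residue field embeds in $\mathbb F_q$. Condition (A2) says that the interval $(0,v(\varpi)]$ of the value group has at most $e$ elements. Thus the admissible valuations are the primes above $\mathfrak p$ of relative type at most $\tau$ in [ADF]. The intersection of their rings is the holomorphy ring $R^\tau_{\mathfrak p}(F)$, and the associated Pythagoras number is $\pi_{\mathfrak p}^\tau(F)$ (see §7). The classical case is $K=\mathbb Q$, $\varpi=q=p$, $e=f=1$.

Let $\mathcal C_n$ be the class of fields of transcendence degree at most $n$ over some field $k\supseteq K$ that carries a henselian admissible valuation. It contains every function field of dimension at most $n$ over every finite extension of $K_{\mathfrak p}$.

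**Theorem C.** *There is $C=C(K,\mathfrak p,\tau,n)$ such that $\pi^\tau_{\mathfrak p}(F)\le C$ for all $F\in\mathcal C_n$. A single existential formula defines $R^\tau_{\mathfrak p}(F)$ in all these fields.*

All three theorems follow from a uniform local–global principle.

**Theorem D.** *For all $n,s\ge0$ there is an explicit existential formula $\varphi_{n,s}(a_1,\dots,a_s)$, in the language of rings with constants from $K$, with the following properties for every field $F\supseteq K$ and every $a\in F^s$.*

1. *If $F\models\varphi_{n,s}(a)$, then no admissible valuation $v$ of $F$ has $a_1,\dots,a_s\in\mathcal O_v$.*
2. *If $F\in\mathcal C_n$, the converse holds.*

*For fixed $(K,\mathfrak p,\tau)$, the formula has $2^{O(\nu\log\nu)}$ quantifiers, where $\nu=n+s+2$.*

### Method

Theorem D resembles the local–global principle behind the characterization of the rings $C(X,\mathbb Q_p)$ by Volkweis Leite and Prestel [LP]. A divisibility that holds at every point of the $p$-adic valuation spectrum should be an algebraic consequence of the Kochen relations. In $C(X,\mathbb Q_p)$ it can even be expressed by the solvability of one equation [LP, Proposition 4.7]. That equation requires extracting roots, which is not possible in a function field. Theorem D provides a substitute.

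The local–global principle gives a certificate involving an unbounded number of Kochen values and a polynomial of unbounded degree (§2). We first reduce the number of Kochen values to $n+2$ (§3).

The main difficulty is the degree. Higher Pfister forms cannot remove it, because they are isotropic over $\mathbb Q_p$. We use instead the phenomenon by which Arkhipov and Karatsuba [AK], Brownawell [Br], and Lewis and Montgomery [LM] showed that $\mathbb Q_p$ is not a $C_i$ field for any $i$: the first $d$ power sums control *exponentially* many $p$-adic variables (§4). On the other hand, *polynomially* many variables suffice to make any sufficiently small polynomial one coordinate of a solution of a prescribed power-sum system (§5). For large $d$ these two ranges overlap.

As in [ADF], the constant $C$ is obtained by compactness and is not explicit. We do not treat $\mathbb Q(X_1,\dots,X_n)$, and we do not answer the question in [ADF] whether some field has infinite $p$-Pythagoras number.

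## 2. The local–global principle

Put
$$\wp(X)=X^q-X,\qquad \beta(X)=\frac{\wp(X)}{\wp(X)^2-1},\qquad\gamma(X)=\frac{\beta(X)^e}{\varpi}.$$
A *pole* of $\gamma$ in $F$ is an element $x$ with $\wp(x)^2=1$.

**Lemma 1.** *Let $w\in\mathcal V(F)$, and let $x\in F$ not be a pole.*

*(a) We have $w(\beta(x))>0$ if and only if $w(x)<0$ or $w(\wp(x))>0$.*

*(b) If $w(x)>0$, then $w(\beta(x))=w(x)$.*

*(c) The valuation $w$ is admissible if and only if $\gamma$ has no pole in $F$ and $\gamma(F)\subseteq\mathcal O_w$.*

*Proof.* We have $w(x)<0$ exactly when $w(\wp(x))<0$, and then $w(\beta(x))=-w(\wp(x))>0$. If $w(\wp(x))>0$, then $w(\beta(x))=w(\wp(x))$. If $w(\wp(x))=0$, then $w(\beta(x))\le0$. This proves (a). Part (b) follows because $w(\wp(x))=w(x)$ when $w(x)>0$.

Suppose $w$ is admissible. By (A1), $w(\wp(y))\neq0$ for every $y\in F$. Hence there is no pole and $w(\beta(y))>0$, so $\gamma(y)\in\mathcal O_w$ by (A2).

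Conversely, $\gamma(y)\in\mathcal O_w$ means $e\,w(\beta(y))\ge w(\varpi)>0$. If this holds for all $y$, then (a) gives (A1) and (b) gives (A2). ∎

The next lemma is the field case of the local–global principle. Compare [LP, Theorem 2.5] and [PR, §6].

**Lemma 2.** *(a) If $\mathcal O_{\mathfrak p}\subseteq A\subseteq F$ is a ring and $\varpi^{-1}\notin A$, then $A\subseteq\mathcal O_w$ for some $w\in\mathcal V(F)$.*

*(b) Suppose that $\gamma$ has no pole in $F$, and that no admissible valuation ring of $F$ contains $a_1,\dots,a_s$. Then there are $x_1,\dots,x_l\in F$ with*
$$\varpi^{-1}\in\mathcal O_{\mathfrak p}[a_1,\dots,a_s,\gamma(x_1),\dots,\gamma(x_l)].$$

*Proof.* For (a), choose a maximal ideal of $A$ containing $\varpi$ and apply Chevalley's extension theorem. For (b), put $A=\mathcal O_{\mathfrak p}[a_1,\dots,a_s,\gamma(F)]$. By Lemma 1(c), any $w\in\mathcal V(F)$ with $A\subseteq\mathcal O_w$ would be admissible. So there is no such $w$, and $\varpi^{-1}\in A$ by (a). ∎

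## 3. Reduction to $n+2$ Kochen values

The following argument is modelled on Kronecker's proof that an algebraic subset of $n$-space can be defined by $n+1$ equations. It does not need henselianity.

**Proposition 3.** *Let $k\supseteq K$ have an admissible valuation with ring $\mathcal O$. Let $F/k$ have transcendence degree at most $n$, and suppose that $\gamma$ has no pole in $F$. Put $W=\{w\in\mathcal V(F):\mathcal O\subseteq\mathcal O_w\}$. For any $x_1,\dots,x_l\in F$ there are $u_0,\dots,u_{n+1}\in F$ such that, for all $w\in W$,*
$$\gamma(u_0),\dots,\gamma(u_{n+1})\in\mathcal O_w\quad\Longrightarrow\quad\gamma(x_1),\dots,\gamma(x_l)\in\mathcal O_w.$$

*Proof.* We may replace $F$ by $k(x_1,\dots,x_l)$.

**Step 1: a model.** Let $\mathcal X$ be the reduced closure in $(\mathbb P^1_{\mathcal O})^l\times_{\mathcal O}\mathbb P^l_{\mathcal O}$ of the image of the $F$-point
$$\big((1:x_1),\dots,(1:x_l),\ (\varpi:\beta(x_1):\dots:\beta(x_l))\big).$$
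It is an integral projective $\mathcal O$-scheme with function field $F$. In particular, every finite subset of $\mathcal X$ lies in an affine open set. At each $z\in\mathcal X$:

* (i) for each $i$, either $x_i\in\mathcal O_{\mathcal X,z}$ or $x_i^{-1}\in\mathfrak m_z$;
* (ii) the $\mathcal O_{\mathcal X,z}$-module generated by $\varpi,\beta(x_1),\dots,\beta(x_l)$ is generated by one of these elements.

By (A2), the maximal ideal of $\mathcal O$ is the radical of $\varpi\mathcal O$. Hence every $w\in W$ extends the given valuation of $k$. It therefore has a centre $z(w)$ on the special fibre $\mathcal X_0$, which is a projective scheme over a finite field.

By Chevalley's theorem, every point of $\mathcal X_0$ is such a centre. The residue field of any $w\in W$ has transcendence degree at most $n$ over $\mathbb F_p$, because algebraically independent residues lift to elements algebraically independent over $k$. Thus $\dim\mathcal X_0\le n$.

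Call $z\in\mathcal X_0$ *small* if its residue field embeds in $\mathbb F_q$. Small points are closed.

**Step 2: restricting the centre.** Let $Z\subseteq\mathcal X_0$ be closed. We claim that there are $u\in F$ and a closed set $Z'\subseteq Z$ such that

* $Z'$ contains no non-small generic point of $Z$;
* if $w\in W$, $z(w)\in Z$ and $\gamma(u)\in\mathcal O_w$, then $z(w)\in Z'$.

If all generic points of $Z$ are small, take $Z'=Z$ and $u=0$. Otherwise let $\eta_1,\dots,\eta_j$ be the non-small ones. None is a specialization of another, so they give the maximal ideals of the semilocal ring of $\mathcal X$ at these points. By the Chinese remainder theorem, that ring contains an element $u$ with $u(\eta_i)^q\ne u(\eta_i)$ for all $i$.

Let $U\subseteq\mathcal X$ be the open set on which $u$ is regular and $\wp(u)$ is invertible. It contains every $\eta_i$. If $z(w)\in U$, then $w(\wp(u))=0$, so $w(\gamma(u))<0$ by Lemma 1(a). Thus $Z'=Z\setminus U$ has the required properties.

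Start with $Z_0=\mathcal X_0$ and apply the claim $n+1$ times. This gives $u_0,\dots,u_n$ and closed sets $Z_0\supseteq\dots\supseteq Z_{n+1}$. Each step removes the generic points of all positive-dimensional components, so $\dim Z_j\le n-j$ for $j\le n$. Hence $Z_n$ is finite, and $\Sigma=Z_{n+1}$ is a finite set of small points. Moreover, for $w\in W$,
$$\gamma(u_0),\dots,\gamma(u_n)\in\mathcal O_w\quad\Longrightarrow\quad z(w)\in\Sigma.$$
If $\Sigma$ is empty, take $u_{n+1}=0$ and we are done.

**Step 3: the last element.** Let $A$ be the semilocal ring of $\mathcal X$ at $\Sigma$. By (ii), the finitely generated fractional ideal $\varpi A+\sum_i\beta(x_i)A$ is locally principal, hence invertible. An invertible fractional ideal of a semilocal domain is principal. Let $u_{n+1}=b$ be a generator.

Suppose $w\in W$ and $\gamma(u_0),\dots,\gamma(u_{n+1})\in\mathcal O_w$. Then $z(w)\in\Sigma$, so $A\subseteq\mathcal O_w$ and
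$$w(b)=\min\{w(\varpi),w(\beta(x_1)),\dots,w(\beta(x_l))\}.$$
Since $z(w)$ is small, (i) and Lemma 1(a) give $w(\beta(x_i))>0$ for all $i$. Hence $w(b)>0$. By Lemma 1(b), the condition $\gamma(b)\in\mathcal O_w$ now says $e\,w(b)\ge w(\varpi)$. Therefore $e\,w(\beta(x_i))\ge w(\varpi)$ for all $i$, as required. ∎

## 4. Two kinds of equations that force boundedness

### Power sums

For admissible $v$, the local ring $\mathcal O_v/p\mathcal O_v$ has at most $B=q^{e e_0}$ elements, where $e_0$ is the ramification index of $\mathfrak p$ over $p$. Put $E=B!$. Then
$$y^E\equiv1 \pmod{p\mathcal O_v}\ \text{ for }y\in\mathcal O_v^\times,\qquad y^E\equiv0\pmod{p\mathcal O_v}\ \text{ for }y\in\mathfrak m_v.\tag{2}$$
In the classical case one may take $E=p-1$ instead.

The next lemma is a simple variant of the constructions in [AK, Br, LM].

**Lemma 4.** *Let $r\ge1$, $d=E(2r-1)$ and $N+1<p^r$. Let $v$ be admissible on $F$, and suppose $y_0,\dots,y_N\in F$ satisfy*
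$$y_0^i+\dots+y_N^i\in\mathcal O_v\qquad(1\le i\le d).$$
*Then $v(y_j)>-r\,v(p)$ for every $j$.*

*Proof.* Consider
$$J(Z)=\sum_{i=r}^{2r-1}\binom{2r-1}{i}Z^i(1-Z)^{2r-1-i}.$$
In $\mathbb Z[Z]$, the polynomial $J$ is divisible by $Z^r$. By the binomial theorem, $1-J$ is divisible by $(1-Z)^r$. So (2) shows that, modulo $p^r\mathcal O_v$, the value $J(y^E)$ is $1$ for $y\in\mathcal O_v^\times$ and $0$ for $y\in\mathfrak m_v$.

Let $y_*$ have the least value among the $y_j$, and suppose $v(y_*)\le-r\,v(p)$. The elements $y'_j=y_j/y_*$ lie in $\mathcal O_v$, and their first $d$ power sums lie in $p^r\mathcal O_v$. The polynomial $J(Y^E)$ has integer coefficients, degree at most $d$, and no constant term. Hence
$$\sum_jJ\big((y_j')^E\big)\in p^r\mathcal O_v.$$
Modulo $p^r\mathcal O_v$, this sum is the number of units among the $y_j'$. That number lies between $1$ and $N+1<p^r$, so it is not in $p^r\mathcal O_v\cap\mathbb Z=p^r\mathbb Z$. This is a contradiction. ∎

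### A Pell equation

We need one equation that certifies the integrality of certain monic polynomials of arbitrarily large degree. The use of Pell equations to produce such polynomials follows Denef [De]. Traces of norm-one elements were used to certify integrality by Poonen [Po].

Fix a prime $\ell$ not dividing $[\mathbb F_q:\mathbb F_p]$. The norm-one subgroup of $\mathbb F_{p^\ell}^\times$ has more than $p-1$ elements, so it contains an element of degree $\ell$ over $\mathbb F_p$. Lift its minimal polynomial to a monic $\chi\in\mathbb Z[X]$ with $\chi(0)=(-1)^\ell$. The reduction of $\chi$ is irreducible over every subfield of $\mathbb F_q$.

For an indeterminate $a$, consider the free $\mathbb Z[a]$-algebra
$$\mathbb Z[a][X]\big/\big(\chi(X)-aX^{\ell-1}\big),$$
and let $\theta$ be the class of $X$. For $z=(z_0,\dots,z_{\ell-1})$, let $\operatorname{Nm}(a;z)$ and $\operatorname{Tr}(a;z)$ be the norm and trace of $\sum z_i\theta^i$. Both are polynomials in $a$ and $z$ with integer coefficients.

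**Lemma 5.** *(a) Let $v$ be admissible on $F$. If $a\in\mathfrak m_v$, $z\in F^\ell$ and $\operatorname{Nm}(a;z)=1$, then $\operatorname{Tr}(a;z)\in\mathcal O_v$.*

*(b) For each $m\ge1$ there is $z^{(m)}(a)\in\mathbb Z[a]^\ell$ such that $\operatorname{Nm}(a;z^{(m)}(a))=1$ and $D_m(a):=\operatorname{Tr}(a;z^{(m)}(a))$ is monic of degree $m$.*

*Proof.* (a) Modulo $\mathfrak m_v$, the form $\operatorname{Nm}(a;\cdot)$ is the norm form of a field extension of degree $\ell$ of the residue field, so it is anisotropic. Scaling $z$ to a primitive vector gives $v(\operatorname{Nm}(a;z))=\ell\min_iv(z_i)$. Thus all $z_i$ lie in $\mathcal O_v$, and so does the trace.

(b) Take the coordinates of $\theta^m$. The norm of $\theta$ is $(-1)^\ell\chi(0)=1$. The first elementary symmetric function of the roots of $\chi(X)-aX^{\ell-1}$ lies in $a+\mathbb Z$, and the others lie in $\mathbb Z$. Newton's identities show by induction that the $m$-th power sum of the roots is monic of degree $m$ in $a$. ∎

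## 5. A power-sum identity of bounded length

In the next proposition, the number $N$, the polynomials $U_j$ and the exponent $c$ are all independent of the degree $m$.

**Proposition 6.** *Let $\nu,d\ge1$ and $N=\sum_{i=1}^d i^\nu$. There are $U_1,\dots,U_N\in\mathbb Z[S_1,\dots,S_\nu]$ and an integer $c\ge0$ with the following property.*

*Let $\mathcal O$ be a henselian valuation ring of characteristic $0$ and residue characteristic $p$. Let $P\in\mathcal O[T]$ be monic of degree $m\ge1$, and let $G\in\mathcal O[T_1,\dots,T_\nu]$ have degree at most $m$ in each variable. Then there are $Y_1,\dots,Y_N\in\mathcal O[T_1,\dots,T_\nu]$ with*
$$(p^{2c+1}G)^i+\sum_{j=1}^NY_j^i=\sum_{j=1}^NU_j\big(P(T_1),\dots,P(T_\nu)\big)^i\qquad(1\le i\le d).\tag{3}$$

*Proof.* **Step 1: choice of the $U_j$ and $c$.** Let $L_i\subset\mathbb Q[S_1,\dots,S_\nu]$ be the space of polynomials of degree at most $i$ in each variable. The space $L=L_0\oplus\dots\oplus L_{d-1}$ has dimension $N$. We claim that it is spanned by the vectors
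$$(1,\,2U,\,3U^2,\dots,\,dU^{d-1}),\qquad U\in L_1\cap\mathbb Z[S_1,\dots,S_\nu].\tag{4}$$

Suppose a linear functional $(\lambda_0,\dots,\lambda_{d-1})$ kills these vectors. The polynomial function $U\mapsto\sum_i(i+1)\lambda_i(U^i)$ on $L_1$ vanishes on a lattice, hence identically. So each homogeneous part $\lambda_i(U^i)$ vanishes identically. By polarization, $\lambda_i$ kills all products of $i$ elements of $L_1$. These products span $L_i$, so $\lambda_i=0$. This proves the claim.

Choose $U_1,\dots,U_N$ whose vectors (4) form a basis of $L$. Clearing finitely many denominators gives $c\ge0$ with the following property. For each $1\le i\le d$ and each monomial $\mu\in L_{i-1}$, there are $\xi_1,\dots,\xi_N\in\mathbb Z_{(p)}$ such that, for $1\le i'\le d$,
$$\sum_{j}\xi_j\,i'\,U_j^{\,i'-1}=\begin{cases}p^c\mu&\text{if }i'=i,\\0&\text{if }i'\neq i.\end{cases}\tag{5}$$

**Step 2: the linearized system.** Let $\mathcal R_b$ be the free $\mathcal O$-module of polynomials in $T_1,\dots,T_\nu$ of degree at most $b$ in each variable. Write $\mathbf P=(P(T_1),\dots,P(T_\nu))$, and put
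$$V_j=U_j(\mathbf P)\in\mathcal R_m,\qquad\mathcal M=\bigoplus_{i=1}^d\mathcal R_{im}.$$
Define
$$\Phi:\mathcal R_m^N\to\mathcal M,\qquad\Phi(\delta)_i=\sum_j\big((V_j+\delta_j)^i-V_j^i\big).$$
In the monomial bases, $\Phi$ is a polynomial map with coefficients in $\mathcal O$ and no constant term. Its linear part is given by
$$\Lambda(\delta)_i=\sum_j iV_j^{i-1}\delta_j.$$

Take $i$, $\mu$ and $\xi_j$ as in (5), and let $H\in\mathcal R_m$. Since $\mathbb Z_{(p)}\subseteq\mathcal O$, we may apply $\Lambda$ to $(\xi_1H,\dots,\xi_NH)$. The result has $p^c\mu(\mathbf P)H$ in position $i$ and zero elsewhere.

The products $\mu(\mathbf P)H$ span $\mathcal R_{im}$ over $\mathcal O$. Indeed, in one variable the polynomials $P^aT^b$ with $0\le a\le i-1$ and $0\le b\le m$ include a monic polynomial of every degree from $0$ to $im$. The case of $\nu$ variables follows by taking tensor products.

Thus the image of $\Lambda$ contains $p^c\mathcal M$. As $\mathcal M$ is free, there is an $\mathcal O$-linear map $\Gamma:\mathcal M\to\mathcal R_m^N$ with $\Lambda\Gamma=p^c\operatorname{id}$.

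**Step 3: Hensel's lemma.** All terms of $\Phi-\Lambda$ have degree at least $2$. Therefore
$$\Phi(p^{c+1}\Gamma\omega)=p^{2c+1}\big(\omega+p\,\Theta(\omega)\big)$$
for a polynomial map $\Theta:\mathcal M\to\mathcal M$ with coefficients in $\mathcal O$. Put
$$\omega_0=\big(-p^{(2c+1)(i-1)}G^i\big)_{1\le i\le d}\in\mathcal M.$$
The equation $\omega+p\,\Theta(\omega)=\omega_0$ is a square polynomial system over $\mathcal O$. Modulo the maximal ideal, it has the solution $\omega_0$ and its Jacobian matrix is the identity. By the multivariate Hensel lemma, which holds in every henselian local ring, it has a solution $\omega\in\mathcal M$.

For $\delta=p^{c+1}\Gamma\omega$ we get $\Phi(\delta)_i=-(p^{2c+1}G)^i$. So the polynomials $Y_j=V_j+\delta_j$ satisfy (3). ∎

## 6. Proof of Theorem D

Put $\nu=n+s+2$. Choose the least $r\ge1$ with
$$p^r>1+\big(E(2r-1)\big)^{\nu+1}.$$
Such an $r$ exists because the left side is exponential in $r$ and the right side is polynomial. Put $d=E(2r-1)$, and take $N$, $U_1,\dots,U_N$ and $c$ from Proposition 6. Since $N\le d^{\nu+1}$, we have $N+1<p^r$.

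### The formula

Take unknowns $u_0,\dots,u_{n+1}$ and $y_1,\dots,y_N$, together with $\ell$-tuples of unknowns $\mathbf z_1,\dots,\mathbf z_\nu$. Use the abbreviations
$$(t_1,\dots,t_\nu)=\big(a_1,\dots,a_s,\gamma(u_0),\dots,\gamma(u_{n+1})\big),\qquad\sigma_j=\operatorname{Tr}(\wp(t_j);\mathbf z_j).$$
The formula $\varphi_{n,s}(a)$ says that either $\gamma$ has a pole, or the following system has a solution in which no $u_j$ is a pole:
$$\operatorname{Nm}(\wp(t_j);\mathbf z_j)=1\qquad(1\le j\le\nu),\tag{6}$$
$$p^{-ri}+\sum_{j=1}^Ny_j^i=\sum_{j=1}^NU_j(\sigma_1,\dots,\sigma_\nu)^i\qquad(1\le i\le d).\tag{7}$$
After clearing denominators, this is an existential formula over $K$.

The system has $n+2+\ell\nu+N$ unknowns. We have $r=O(\nu\log\nu)$, hence $d=O(\nu\log\nu)$ and $N\le d^{\nu+1}=2^{O(\nu\log\nu)}$. This gives the stated bound.

### Proof of (1)

Suppose $F\models\varphi_{n,s}(a)$, and suppose $v$ is admissible with $a_1,\dots,a_s\in\mathcal O_v$. By Lemma 1(c), $\gamma$ has no pole, so (6) and (7) have a solution. The same lemma shows that all $t_j$ lie in $\mathcal O_v$.

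By (A1), $\wp(t_j)\in\mathfrak m_v$. So (6) and Lemma 5(a) give $\sigma_j\in\mathcal O_v$, and the right sides of (7) lie in $\mathcal O_v$. Lemma 4, applied with $y_0=p^{-r}$, now gives $v(p^{-r})>-r\,v(p)$. This is absurd.

### Proof of (2)

Let $F$ have transcendence degree at most $n$ over $k$, and let $\mathcal O$ be a henselian admissible valuation ring of $k$. Suppose that no admissible valuation ring of $F$ contains $a_1,\dots,a_s$. We may assume that $\gamma$ has no pole in $F$.

Choose $x_1,\dots,x_l$ by Lemma 2(b), and then $u_0,\dots,u_{n+1}$ by Proposition 3. This determines $t=(t_1,\dots,t_\nu)$. We claim that
$$\varpi^{-1}\in\mathcal O[t_1,\dots,t_\nu].$$
Otherwise Lemma 2(a) gives $w\in\mathcal V(F)$ with $\mathcal O[t]\subseteq\mathcal O_w$. The ring $\mathcal O_w$ contains $\mathcal O_{\mathfrak p}$ and all the $a_i$. By Proposition 3 it also contains all the $\gamma(x_i)$. Hence it contains $\varpi^{-1}$, which is a contradiction.

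Since $p$ is a power of $\varpi$ times a unit of $\mathcal O_{\mathfrak p}$, we get $p^{-1}\in\mathcal O[t]$. Choose $G\in\mathcal O[T_1,\dots,T_\nu]$ with
$$G(t)=p^{-r-2c-1}.$$
Choose $m\ge1$ such that $G$ has degree at most $qm$ in each variable. With the notation of Lemma 5(b), put
$$P(T)=D_m(\wp(T)),\qquad\mathbf z_j=z^{(m)}(\wp(t_j)).$$
Then $P$ is monic of degree $qm$, the equations (6) hold, and $\sigma_j=P(t_j)$.

Apply Proposition 6 to $P$ and $G$, and put $y_j=Y_j(t)$. Evaluating (3) at $t$ gives exactly (7). Thus $F\models\varphi_{n,s}(a)$. ∎

## 7. Proofs of Theorems A, B and C

Let $b\in F^\times$ and let $v$ be admissible. By (A2), $b\notin\mathcal O_v$ if and only if $(\varpi b^e)^{-1}\in\mathcal O_v$. Consider the existential formula
$$\psi(b):\qquad b=0\ \ \vee\ \ \exists a\,\big(\varpi ab^e=1\wedge\varphi_{n,1}(a)\big).$$
Writing $\psi(F)$ for the set it defines, Theorem D gives
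$$\psi(F)\subseteq R^\tau_{\mathfrak p}(F)\ \text{ for every }F\supseteq K,\qquad\psi(F)=R^\tau_{\mathfrak p}(F)\ \text{ for }F\in\mathcal C_n.\tag{8}$$

**Proof of Theorem C.** The second assertion is contained in (8).

In [ADF, §§2.2 and 3], the ring $R^\tau_{\mathfrak p}(F)$ is written, for every $F\supseteq K$, as the union of an increasing chain of sets $R^\tau_{\mathfrak p,j}(F)$. These consist of the elements having a Kochen representation of complexity at most $j$. Each is defined by an existential formula $\rho_j$ over $K$ that does not depend on $F$. By definition, $\pi^\tau_{\mathfrak p}(F)$ is the least $j$ with $R^\tau_{\mathfrak p,j}(F)=R^\tau_{\mathfrak p}(F)$.

We use compactness as in [ADF, §3]. By the inclusion in (8), no element of any field extension of $K$ satisfies $\psi$ together with all the $\neg\rho_j$. Hence there is $C$ such that $\psi$ implies $\rho_C$ in every field extension of $K$. The equality in (8) then gives $\pi^\tau_{\mathfrak p}(F)\le C$ for $F\in\mathcal C_n$. ∎

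**Proof of Theorem A.** We are now in the classical case. By (1) and (8), in every field $F$ of characteristic $0$, each element of $\psi(F)$ has the form
$$\frac{g'(\gamma(x_1),\dots,\gamma(x_l))}{1+p\,h'(\gamma(x_1),\dots,\gamma(x_l))}$$
for some pair $(g',h')$ of integer polynomials. By compactness, finitely many pairs $(g_1,h_1),\dots,(g_I,h_I)$ suffice for all such fields. Regard them as polynomials in a common set of variables. With new variables $W_1,\dots,W_I$, put
$$g=\sum_iW_ig_i,\qquad h=\sum_iW_ih_i.$$

We have $\gamma(0)=0$. Also $1\in\gamma(k)$. Indeed, the polynomial $\wp(X)-p(\wp(X)^2-1)$ has the simple root $0$ modulo $p$. By Hensel's lemma it has a root in the maximal ideal of the valuation ring of $k$, and $\gamma$ takes the value $1$ there.

We can therefore select any pair $(g_i,h_i)$ by substituting the Kochen values $0$ and $1$ for the new variables. By (8), every element of $R_p(F)$ has the form stated in Theorem A. The reverse inclusion follows from (1). ∎

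**Proof of Theorem B.** Since $\varphi_{n,0}$ is an existential sentence, there is a reduced $\mathbb Q$-scheme $V$ of finite type such that, for all fields $F$ of characteristic $0$,
$$F\models\varphi_{n,0}\iff V(F)\ne\emptyset.$$
By Theorem D(1), $V(\mathbb Q_p)=\emptyset$.

Stratify $V$ into finitely many smooth irreducible affine varieties $V_i$. By Hironaka's theorem, each has a smooth projective compactification $\overline V_i$. By the implicit function theorem, a $\mathbb Q_p$-point of $\overline V_i$ could be moved into the dense open set $V_i$. Hence $\overline V=\coprod_i\overline V_i$ has no $\mathbb Q_p$-point.

Embed $\overline V$ in a projective space as the zero set of integer forms $H_1,\dots,H_j$ of a common degree. Let $\mathcal N$ be the norm form of $\mathbb Z[X]/(X^j-p)$, which is anisotropic over $\mathbb Q_p$. Put
$$\Psi=\mathcal N(H_1,\dots,H_j).$$
Then $\Psi$ is anisotropic over $\mathbb Q_p$. Every formally $p$-adic field embeds in a $p$-adically closed field, and such a field is elementarily equivalent to $\mathbb Q_p$ [PR, §§3 and 5]. So $\Psi$ is anisotropic over every formally $p$-adic field.

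Conversely, suppose $F\in\mathcal C_n$ is not formally $p$-adic. Then $V(F)\neq\emptyset$ by Theorem D(2). Hence $\overline V(F)\ne\emptyset$, and $\Psi$ is isotropic over $F$.

Finally, the function field of a smooth irreducible $\mathbb Q_p$-variety is formally $p$-adic if and only if the variety has a $\mathbb Q_p$-point [PR, §7]. This gives the last assertion. ∎
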